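\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal bounds for the spectral function]
{Optimal bounds for the spectral function of Dirichlet and magnetic Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the best constant in the pointwise bound
$e(x,x;\lambda)\leq C\lambda^{d/2}$ for the spectral function of the Dirichlet
Laplacian on an arbitrary open subset of $\R^d$. It is attained at the centre of a
ball. More generally, no normalised function with spectrum in $[0,\lambda]$ is more
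concentrated than the ground state of the ball with first eigenvalue $\lambda$.
This extends Chiti's $L^2\to L^q$ inequalities from eigenfunctions to spectral
projections. We also find the best constants for pointwise Riesz means of order at
most two. All bounds hold, and remain optimal, for arbitrary magnetic fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the Dirichlet Laplacian on an open set $U\subset\R^d$ and let
$\Pi(\lambda)$ be its spectral projection onto $[0,\lambda]$. The integral kernel
$e(x,y;\lambda)$ of $\Pi(\lambda)$ is called the spectral function. If the spectrum
is discrete, with eigenvalues $\lambda_k$ and orthonormal eigenfunctions $u_k$, then
\[
 e(x,x;\lambda)=\sum_{\lambda_k\leq\lambda}|u_k(x)|^2 ,
\]
while for $U=\R^d$ one has
\[
 e_0(x,x;\lambda)=\frac{\lambda^{d/2}}{(4\pi)^{d/2}\,\Gamma(\frac d2+1)} .
\]
Many wavelengths away from the boundary $e$ is close to $e_0$. Safarov
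(\cite{Safarov}) gave explicit estimates of this kind which do not depend on the
boundary condition, and Li and Strohmaier (\cite{LS}) extended the upper estimate to
vector-valued functions. These bounds blow up as $x$ approaches $\partial U$. The
standard bound that is uniform in both $x$ and $U$ comes from the domain
monotonicity of the heat kernel (see e.g. \cite{Davies,BHV}) and is
\begin{equation}\label{heat}
 e(x,x;\lambda)\leq\inf_{t>0}\,e^{\lambda t}(4\pi t)^{-d/2}
 =\Big(\frac{e\lambda}{2\pi d}\Big)^{d/2}.
\end{equation}
To our knowledge the constant in \eqref{heat} has not been improved, and the optimal
one has not been identified.

For a single eigenfunction the corresponding problem was solved long ago. Let
$j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{d/2-1}$. The ball
$B_\lambda$ with centre $0$ and radius $j_1/\sqrt\lambda$ has first Dirichlet
eigenvalue $\lambda$. Its positive $L^2$-normalised ground state $\varphi_\lambda$ is
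a multiple of $|y|^{1-d/2}J_{d/2-1}(\sqrt\lambda|y|)$, and
\begin{equation}\label{Cd}
 \|\varphi_\lambda\|_\infty^2=\varphi_\lambda(0)^2=C_d\lambda^{d/2},\qquad
 C_d=\frac{4}{(4\pi)^{d/2}\,\Gamma(\frac d2)\,j_1^2\,J_{d/2}(j_1)^2}.
\end{equation}
Following work of Payne and Rayner (\cite{PR}), Chiti (\cite{Chiti1,Chiti2}) proved
that every $L^2$-normalised Dirichlet eigenfunction $u$ of a bounded domain with
eigenvalue $\lambda$ satisfies
\begin{equation}\label{chiti}
 \|u\|_q\leq\|\varphi_\lambda\|_q\qquad(2\leq q\leq\infty).
\end{equation}
There are by now versions for magnetic fields (\cite{FLM}) and for metric measure
spaces (\cite{GM}), as well as stability estimates (\cite{Amato}). All of them
concern one eigenfunction at a time. The underlying inequality
$-\Delta|u|\leq\lambda|u|$ is lost when eigenfunctions with different eigenvalues are
added.

The same question arises for a magnetic Laplacian $H=(-i\nabla-A)^2$ on $\R^d$, where
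$e(x,x;\lambda)$ is the density of a non-interacting Fermi gas with Fermi energy
$\lambda$. By the diamagnetic inequality, $F(H)(x,x)\leq F(-\Delta)(x,x)$ for
$F(E)=e^{-tE}$. Erd\H{o}s, Loss and Vougalter (\cite{ELV}) showed that for constant
fields this extends to non-negative convex $F$ vanishing at infinity, and asked for
which such $F$ it holds for general fields. The main examples are the Riesz means
$F(E)=(\Lambda-E)_+^\gamma$. For these Frank and Hansson (\cite{FH}) showed that the
inequality fails for an Aharonov--Bohm field. It is therefore natural to ask by what
factor it can fail.

In this paper we find the optimal constant in \eqref{heat}, extend \eqref{chiti} to
the whole range of $\Pi(\lambda)$, and compute the factor just mentioned for
$0\leq\gamma\leq2$. The proof rests on a local inequality, with weights supported in a
single ball, for solutions of the heat equation that exist for all negative times. The
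weights come from probability theory. They describe the fastest strong stationary time
of Brownian motion conditioned to stay in the ball. Such times were introduced by
Aldous and Diaconis (\cite{AD}). Their description by monotone likelihood ratios and
by sums of exponential variables is due to Diaconis and Fill (\cite{DF}) for birth and
death chains, and was developed for diffusions in \cite{FL,Miclo}. Lemmas
\ref{lem:weights} and \ref{lem:laplace} below are analytic versions of these facts,
which we prove directly. The use of symmetrisation for the heat equation is also
classical (\cite{Bandle}).

We now state the results. Let $d\geq1$, and extend functions on $U$ by zero. A
non-negative self-adjoint operator $H$ in $L^2(U)$ will be called \emph{dominated} if
\begin{equation}\label{dom}
 |e^{-tH}f|\leq e^{t\Delta}|f|\qquad(t>0,\ f\in L^2(U)),
\end{equation}
where $e^{t\Delta}$ is the heat semigroup of $\R^d$. The Dirichlet Laplacian on any
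open set is dominated. So is the Dirichlet realisation of $(-i\nabla-A)^2+V$ for
$A\in L^2_{\rm loc}(\R^d;\R^d)$ and $0\leq V\in L^1_{\rm loc}(\R^d)$ (see e.g.
\cite{Frank}). The spectrum of $H$ need not be discrete.

\begin{theorem}\label{thm:point}
If $H$ is dominated and $\lambda>0$, then for almost every $x\in U$
\[
 e(x,x;\lambda)\leq C_d\,\lambda^{d/2}.
\]
For the Dirichlet Laplacian this holds for every $x\in U$, with equality if
$U=B_\lambda$ and $x=0$.
\end{theorem}

For example, $C_3=1/(2\pi^2)$, so in three dimensions the optimal bound is
$e\leq3e_0$. Theorem \ref{thm:point} is the case $q=\infty$ of the next result, in
which $S^*$ is the ball with centre $0$ and the same volume as $S$.

\begin{theorem}\label{thm:conc}
Let $H$ be dominated, $\lambda>0$, and $f\in\Ran\Pi(\lambda)$ with $\|f\|_2=1$. Then
for every set $S\subset\R^d$ of finite measure
\begin{equation}\label{conc}
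 \int_S|f|^2\leq\int_{S^*}\varphi_\lambda^2 .
\end{equation}
Moreover $\|\Pi(\lambda)\|_{L^2\to L^q}\leq\|\varphi_\lambda\|_q$ for
$2\leq q\leq\infty$, with equality for the Dirichlet Laplacian on $B_\lambda$.
\end{theorem}

For Riesz means we put $\gamma_d=\frac d4\big(j_2^2/j_1^2-1\big)$. We will see that
$\gamma_d\geq2$ in every dimension.

\begin{theorem}\label{thm:riesz}
Let $H$ be dominated, $0<\gamma\leq\gamma_d$ and $\Lambda>0$. Then for almost every
$x\in U$
\[
 (\Lambda-H)_+^\gamma(x,x)\leq C_{d,\gamma}\,\Lambda^{\gamma+d/2},\qquad
 C_{d,\gamma}=C_d\,\frac{d^{d/2}(2\gamma)^\gamma}{(d+2\gamma)^{\gamma+d/2}} .
\]
Equality holds for the Dirichlet Laplacian at the centre of $B_\lambda$, where
$\lambda=d\Lambda/(d+2\gamma)$.
\end{theorem}

This inequality is false for $\gamma>2\gamma_d$, and we do not know the best constant
for any $\gamma>\gamma_d$. The three theorems are proved in Section \ref{sec:dom}.
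Section \ref{sec:bc} treats the case of equality and other boundary conditions. In
Section \ref{sec:mag} we show that for $d\geq2$ the constants are also optimal in the
class of magnetic Laplacians on the whole space.

\section{Dominated operators}\label{sec:dom}

We first explain the meaning of the diagonal values. Let $F\geq0$ be a bounded Borel
function on $[0,\infty)$ with bounded support. By \eqref{dom} the operator $e^{-H}$
maps $L^2$ to $L^\infty$, and hence so does $F^{1/2}(H)$. The latter therefore has an
integral kernel, and we set $F(H)(x,x)=\int|F^{1/2}(H)(x,y)|^2dy$. Then
\begin{equation}\label{diag}
 \esssup_{x\in U}F(H)(x,x)=\|F^{1/2}(H)\|^2_{L^2\to L^\infty}.
\end{equation}
For the Dirichlet Laplacian the kernel of $F(H)$ is smooth on $U\times U$ by elliptic
regularity, and $F(H)(x,x)$ is its value on the diagonal.

For the rest of the paper $\lambda>0$ is fixed, and we write $B=B_\lambda$,
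$R=j_1/\sqrt\lambda$, $\varphi=\varphi_\lambda$. Radial functions are also regarded as
functions of $r=|y|$. The eigenvalues of the radial Dirichlet eigenfunctions of $B$
are $a_k=j_k^2/R^2$, so that $a_1=\lambda$. On $B$ we define
\[
 Z=\frac{\nabla\varphi}{\varphi},\qquad L=\Delta+2Z\cdot\nabla,
\]
and we note that $\dv Z=-\lambda-|Z|^2$. A function $g\in C_c^\infty(B)$ is called
\emph{admissible} if it is non-negative, radial and non-increasing in $r$, and
$\int g\varphi^2=1$.

\subsection{Weights on the ball}

Let $g$ be admissible, and let $p(t,y)$ be the solution of the Dirichlet heat equation
in $B$ with $p(0,\cdot)=g\varphi$. It is radial. Since $g\varphi\in C_c^\infty(B)$, it
is smooth on $[0,\infty)\times\overline B$. As $p$ vanishes on $\partial B$ and
$\varphi'(R)\neq0$, the function
\[
 v=e^{\lambda t}\,p/\varphi
\]
is smooth on $[0,\infty)\times\overline B$ as well. It satisfies $\partial_tv=Lv$ in
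$B$. We put
\[
 \beta(t)=v(t,R),\qquad \chi(t,r)=v(t,r)-\beta(t).
\]
Then $\beta(0)=0$, $\chi(0,\cdot)=g$, and
\begin{equation}\label{chieq}
 \partial_t\chi-L\chi=-\beta'(t).
\end{equation}

\begin{lemma}\label{lem:weights}
For each $t\geq0$ the function $\chi(t,\cdot)$ is non-negative and non-increasing in
$r$, and $\chi=\partial_r\chi=0$ on $\partial B$. The function $\beta$ is
non-decreasing. As $t\to\infty$, both $1-\beta(t)$ and $\sup_B\chi(t,\cdot)$ are
$O(e^{-(a_2-\lambda)t})$.
\end{lemma}

\begin{proof}
Multiplying $\partial_tv=Lv$ by $\varphi$ and letting $r\to R$ gives
$\partial_rv(t,R)=0$. Next put $m=r^{d-1}\varphi^2$ and $Q=m\,\partial_rv$. The
equation for $v$ reads $\partial_rQ=m\,\partial_tv$, whence
\[
 \partial_tQ=m\,\partial_r\big(m^{-1}\partial_rQ\big)
 =\partial_r^2Q-\frac{m'}{m}\,\partial_rQ\qquad(0<r<R).
\]
The function $Q$ is continuous on $[0,\infty)\times[0,R]$, vanishes for $r=0$ and
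$r=R$, and is non-positive for $t=0$. For $\varepsilon,T>0$ the equation shows that
$Q-\varepsilon t$ cannot attain its maximum over $[0,T]\times[0,R]$ at a point with
$t>0$ and $0<r<R$. Hence $Q\leq0$, which proves the statements about
$\chi(t,\cdot)$. It also gives
\[
 \int_r^Rm(s)\,\partial_tv(t,s)\,ds=-Q(t,r)\geq0 .
\]
Dividing by $\int_r^Rm$ and letting $r\to R$ we obtain $\beta'(t)\geq0$.

Finally, expand $p$ in radial eigenfunctions. Since $\int g\varphi^2=1$, the
difference $e^{\lambda t}p-\varphi$ is $O(e^{-(a_2-\lambda)t})$ in the graph norm of
every power of the Dirichlet Laplacian, and hence in $C^1(\overline B)$. It vanishes
on $\partial B$, so $v=1+O(e^{-(a_2-\lambda)t})$ uniformly on $\overline B$.
\end{proof}

In particular $\beta'$ is a probability density on $[0,\infty)$. The next lemma is the
local inequality mentioned in the introduction. No boundary condition is imposed on
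$W$.

\begin{lemma}\label{lem:mono}
Let $W:[0,\infty)\to L^2(B;\R)$ be locally Lipschitz. Suppose that for almost every
$t$ we have $W(t)\in H^1(B)$ and
\begin{equation}\label{sub}
 \int_B\chi W\,\partial_tW\geq
 \int_B\big(\nabla(\chi W)\cdot\nabla W-\lambda\chi W^2\big).
\end{equation}
Then for every $T>0$
\[
 \int_Bg\,W(0)^2\leq\int_B\chi(T)\,W(T)^2
 +\int_0^T\|W(t)\|_{L^2(B)}^2\,\beta'(t)\,dt .
\]
\end{lemma}

\begin{proof}
As $\chi$ vanishes to second order on $\partial B$, the function $\chi|Z|^2$ is
bounded, and the vector field $X=\nabla\chi+2\chi Z$ is smooth on $\overline B$ and
vanishes on $\partial B$. Its divergence is $L\chi-2\chi(\lambda+|Z|^2)$. Therefore
\[
 0=\int_B\dv(W^2X)=\int_B\Big(2W\nabla W\cdot\nabla\chi+4\chi W\,\nabla W\cdot Z
 +W^2L\chi-2\chi(\lambda+|Z|^2)W^2\Big).
\]
This can be rearranged as
\[
 2\int_B\big(\nabla(\chi W)\cdot\nabla W-\lambda\chi W^2\big)+\int_BW^2L\chi
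 =2\int_B\chi\,|\nabla W-WZ|^2\geq0 .
\]
Together with \eqref{sub} and \eqref{chieq} it follows that for almost every $t$
\[
 \frac{d}{dt}\int_B\chi W^2\geq\int_B(\partial_t\chi-L\chi)\,W^2
 =-\beta'(t)\int_BW^2 .
\]
The function $t\mapsto\int_B\chi W^2$ is locally Lipschitz, so we may integrate over
$[0,T]$.
\end{proof}

\subsection{Symmetrisation}

For $f\in L^2(\R^d)$ let $f^*$ be the symmetric decreasing rearrangement of $|f|$. We
use the following facts from \cite[Chapter 3]{LL}. Rearrangement preserves $L^q$ norms
and the pointwise order of non-negative functions, and
$\|f^*-h^*\|_2\leq\|f-h\|_2$. The integral of $f^*$ over a ball with centre $0$ is the
supremum of $\int_S|f|$ over all sets $S$ of the same volume. Lastly, the Riesz
rearrangement inequality gives $\int_Se^{s\Delta}|f|\leq\int_{S^*}e^{s\Delta}f^*$. The
last two facts show that
\begin{equation}\label{riesz}
 \big\langle\eta,(e^{s\Delta}|f|)^*\big\rangle
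 \leq\big\langle\eta,e^{s\Delta}f^*\big\rangle
\end{equation}
when $\eta$ is the characteristic function of a ball with centre $0$. By superposition
\eqref{riesz} holds for every non-negative, radial, non-increasing
$\eta\in L^2(\R^d)$.

\begin{theorem}\label{thm:key}
Let $H$ be dominated, $0\leq E_0<(\lambda+a_2)/2$ and $f\in\Ran\Pi(E_0)$. Then for
every admissible $g$
\[
 \int_Bg\,(f^*)^2\leq\int_0^\infty\big\|e^{t(H-\lambda)}f\big\|_2^2\,\beta'(t)\,dt .
\]
\end{theorem}

\begin{proof}
Since $H$ is bounded on $\Ran\Pi(E_0)$, the function $u(t)=e^{t(H-\lambda)}f$ is
defined for all $t\in\R$ and is smooth with values in $L^2$. Thus $W(t)=u(t)^*$ is
locally Lipschitz with values in the Hilbert space $L^2(\R^d)$, and so it is
differentiable at almost every $t$. For $s>0$ we have by \eqref{dom}
\[
 e^{-\lambda s}|u(t-s)|=|e^{-sH}u(t)|\leq e^{s\Delta}|u(t)| .
\]
Rearranging and using \eqref{riesz} we get
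$e^{-\lambda s}\langle\eta,W(t-s)\rangle\leq\langle\eta,e^{s\Delta}W(t)\rangle$, that
is,
\begin{equation}\label{quot}
 \Big\langle\eta,\frac{1-e^{s\Delta}}{s}\,W(t)\Big\rangle\leq
 \Big\langle\eta,\frac{W(t)-e^{-\lambda s}W(t-s)}{s}\Big\rangle .
\end{equation}

Fix $t>0$ at which $W$ is differentiable. First take $\eta=W(t)$. The right hand side
of \eqref{quot} stays bounded as $s\to0$, so Plancherel's theorem and Fatou's lemma
give $W(t)\in H^1(\R^d)$. Now take $\eta=\chi(t)W(t)$, with $\chi(t)$ extended by
zero. By Lemma \ref{lem:weights} this function is non-negative, radial and
non-increasing, and it belongs to $H^1(\R^d)$. Letting $s\to0$ in \eqref{quot} gives
\[
 \langle\nabla\eta,\nabla W(t)\rangle\leq
 \langle\eta,\partial_tW(t)+\lambda W(t)\rangle ,
\]
which is \eqref{sub}. Hence Lemma \ref{lem:mono} applies. We have
$\|W(t)\|_2=\|u(t)\|_2\leq e^{t(E_0-\lambda)}\|f\|_2$ for $t\geq0$, and
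$2(E_0-\lambda)<a_2-\lambda$. So Lemma \ref{lem:weights} shows that
$\int_B\chi(T)W(T)^2\to0$ as $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:point} and \ref{thm:conc}]
Let $f\in\Ran\Pi(\lambda)$ with $\|f\|_2=1$. Then $\|e^{t(H-\lambda)}f\|_2\leq1$ for
$t\geq0$, and Theorem \ref{thm:key} yields
\[
 \int g\,(f^*)^2\leq\int g\,\varphi^2
\]
for every positive multiple $g$ of an admissible function. If $S^*\subset B$, we let
$g$ increase to the characteristic function of the open ball $S^*$ and use
$\int_S|f|^2\leq\int_{S^*}(f^*)^2$. This gives \eqref{conc}. If $S^*\supset B$, the
right hand side of \eqref{conc} equals $1$ and there is nothing to prove.

For $c>0$ apply \eqref{conc} to $S=\{|f|^2>c\}$. We find
\[
 \int(|f|^2-c)_+\leq\int_{S^*}(\varphi^2-c)\leq\int(\varphi^2-c)_+ .
\]
Integration against $c^{q/2-2}\,dc$ gives $\|f\|_q\leq\|\varphi\|_q$ for
$2<q<\infty$, and the choice $c=\varphi(0)^2$ gives $\|f\|_\infty\leq\varphi(0)$. The
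bound of Theorem \ref{thm:point} now follows from \eqref{Cd} and \eqref{diag}. For the
Dirichlet Laplacian on $B$ we may take $f=\varphi$, which gives equality throughout.
\end{proof}

\subsection{Riesz means}

For Theorem \ref{thm:riesz} we need the Laplace transform
\[
 M(z)=\int_0^\infty e^{zt}\beta'(t)\,dt .
\]
By Lemma \ref{lem:weights} it is holomorphic for $\operatorname{Re}z<a_2-\lambda$, and
$M(0)=1$. Let $\Phi_E$ be the radial solution of $-\Delta\Phi_E=E\Phi_E$ on $\R^d$
with $\Phi_E(0)=1$, so that $\varphi=\varphi(0)\Phi_\lambda$ in $B$. The product
formula for Bessel functions (\cite[9.5.10]{AS}) says that
$\Phi_E(R)=\prod_{k\geq1}(1-E/a_k)$. Thus, with a constant $c_1\neq0$,
\begin{equation}\label{product}
 \Phi_{\lambda+z}(R)=c_1\,z\,P(z),\qquad
 P(z)=\prod_{k\geq2}\Big(1-\frac{z}{a_k-\lambda}\Big).
\end{equation}
By Bessel's equation $h(E)=\Phi_E(R)$ satisfies $4Eh''+2d\,h'+R^2h=0$. At $E=\lambda$
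this gives $2P'(0)=h''(\lambda)/h'(\lambda)=-d/(2\lambda)$, or
\begin{equation}\label{sum}
 \sum_{k\geq2}\frac1{a_k-\lambda}=\frac{d}{4\lambda}.
\end{equation}

\begin{lemma}\label{lem:laplace}
For real $z<a_2-\lambda$ we have
\[
 M(z)P(z)=\int_Bg\,\varphi^2\,\frac{\Phi_{\lambda+z}}{\Phi_\lambda}.
\]
\end{lemma}

\begin{proof}
Let $z<0$ and $E=\lambda+z$. Since
$\partial_rp(t,R)=e^{-\lambda t}\varphi'(R)\beta(t)$, Green's formula gives
\[
 \frac{d}{dt}\Big(e^{Et}\int_Bp\,\Phi_E\Big)
 =|\partial B|\,\Phi_E(R)\,\varphi'(R)\,e^{zt}\beta(t).
\]
Integrate over $(0,\infty)$, and use \eqref{product} and
$\int_0^\infty e^{zt}\beta(t)\,dt=-M(z)/z$. The result is
$\int_Bg\varphi\,\Phi_{\lambda+z}=c_2M(z)P(z)$ with $c_2$ independent of $z$. Letting
$z\to0$ shows that $c_2=1/\varphi(0)$. This proves the identity for $z<0$, and the
general case follows by analytic continuation.
\end{proof}

\begin{theorem}\label{thm:mult}
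Let $H$ be dominated, $0\leq E_0<(\lambda+a_2)/2$ and $f\in\Ran\Pi(E_0)$. Then
\[
 \|f\|_\infty^2\leq C_d\lambda^{d/2}\int_{[0,E_0]}
 \frac{d\langle f,\Pi(E)f\rangle}{P(2(E-\lambda))} .
\]
\end{theorem}

\begin{proof}
By the spectral theorem the right hand side in Theorem \ref{thm:key} equals
$\int M(2(E-\lambda))\,d\langle f,\Pi(E)f\rangle$. Let the support of $g$ shrink to the
origin. By Lemma \ref{lem:laplace}, $M$ then tends to $1/P$ uniformly on compact
subsets of $(-\infty,a_2-\lambda)$. The left hand side is
$\int g\varphi^2(f^*/\varphi)^2$, which tends to $\|f\|_\infty^2/\varphi(0)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
Choose $\lambda=d\Lambda/(d+2\gamma)$, so that $\Lambda-\lambda=2\gamma\lambda/d$, and
put
\[
 \theta_k=\frac{2(\Lambda-\lambda)}{a_k-\lambda}\qquad(k\geq2).
\]
Then $\sum_k\theta_k=\gamma$ by \eqref{sum}, and
$0<\theta_k\leq\theta_2=\gamma/\gamma_d\leq1$. In particular
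$\Lambda\leq(\lambda+a_2)/2$. For $E<\Lambda$ let $s=(E-\lambda)/(\Lambda-\lambda)<1$.
Bernoulli's inequality $1-\theta_ks\geq(1-s)^{\theta_k}$ gives
\[
 P(2(E-\lambda))=\prod_{k\geq2}(1-\theta_ks)\geq(1-s)^\gamma
 =\Big(\frac{\Lambda-E}{\Lambda-\lambda}\Big)^\gamma .
\]
For $u\in L^2(U)$ and $0\leq E_0<\Lambda$, Theorem \ref{thm:mult} therefore yields
\[
 \big\|(\Lambda-H)_+^{\gamma/2}\,\Pi(E_0)u\big\|_\infty^2
 \leq C_d\lambda^{d/2}(\Lambda-\lambda)^\gamma\|u\|_2^2
 =C_{d,\gamma}\Lambda^{\gamma+d/2}\|u\|_2^2 .
\]
As $E_0\to\Lambda$ the function on the left converges to $(\Lambda-H)_+^{\gamma/2}u$
in $L^2$, so the limit obeys the same bound. The inequality now follows from
\eqref{diag}. At the centre of $B$ the ground state alone contributes
$(\Lambda-\lambda)^\gamma\varphi(0)^2$, so equality holds there.
\end{proof}

If $\gamma>2\gamma_d$, then $\Lambda>a_2$. The second radial eigenfunction of $B$ then
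makes a further positive contribution at the centre, and the inequality of Theorem
\ref{thm:riesz} fails. It remains to check the lower bound for $\gamma_d$.

\begin{lemma}\label{lem:gamma}
For every $d\geq1$ we have $\gamma_d\geq2$.
\end{lemma}

\begin{proof}
If $j_2\geq3j_1$, then $\gamma_d\geq2d$. This covers $d=1$, where $j_2=3j_1$. For $d=2$
the bounds $j_1<2.41$ and $j_2>5.52$ give $\gamma_2>2.1$. So let $d\geq3$ and
$\delta=j_2-j_1<2j_1$. With $\nu=d/2-1\geq1/2$, the function $w=\sqrt r\,J_\nu(r)$
solves $w''+\big(1-(\nu^2-\frac14)r^{-2}\big)w=0$. The coefficient is non-decreasing,
so by Sturm's comparison theorem the gaps $j_{k+1}-j_k$ are non-increasing. Hence
$j_k\leq j_1+(k-1)\delta$, and for $k\geq2$
\[
 j_k^2-j_1^2\leq(k-1)\delta\,\big(2j_1+(k-1)\delta\big)
 \leq\frac{k(k-1)}2\,\delta\,(2j_1+\delta)=\frac{k(k-1)}2\,(j_2^2-j_1^2).
\]
By \eqref{sum} we conclude that
\[
 \gamma_d=\sum_{k\geq2}\frac{j_2^2-j_1^2}{j_k^2-j_1^2}
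 \geq\sum_{k\geq2}\frac2{k(k-1)}=2 .\qedhere
\]
\end{proof}

\section{Dirichlet and general boundary conditions}\label{sec:bc}

Let $H$ be the Dirichlet Laplacian on $U$. Theorem \ref{thm:point} says that the
maximum of $e(x,x;\lambda)/e_0(x,x;\lambda)$ over all $U$, $x$ and $\lambda$ is
$2d/(j_1J_{d/2}(j_1))^2$. For $d=1,2,3$ this equals $2$, $2.566\ldots$ and $3$, whereas
\eqref{heat} gives $2.066\ldots$, $2.718\ldots$ and $3.24\ldots$. As $d\to\infty$ the
maximum is of order $d^{1/3}$ (see \cite[\S9.5]{AS}), and the bound from \eqref{heat}
is of order $d^{1/2}$.

The case $\gamma=1$ of Theorem \ref{thm:riesz} gives a pointwise inequality of
Li--Yau type. Let $u_1,\dots,u_n$ be any orthonormal eigenfunctions, with eigenvalues
$\lambda_1,\dots,\lambda_n$. For $\Lambda=(1+2/d)\lambda$ we have
$\sum_k(\Lambda-\lambda_k)|u_k(x)|^2\leq C_d\lambda^{d/2}(\Lambda-\lambda)$. Choosing
$\lambda$ with $C_d\lambda^{d/2}=\sum_k|u_k(x)|^2$, when this sum is not zero, we
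obtain
\[
 \sum_{k=1}^n\lambda_k|u_k(x)|^2\geq
 C_d^{-2/d}\Big(\sum_{k=1}^n|u_k(x)|^2\Big)^{1+2/d}\qquad(x\in U).
\]
The constant is attained for $n=1$.

We next describe all cases of equality in Theorem \ref{thm:point}. Capacity means
$H^1$-capacity, and the facts about it that we use can be found in
\cite[Chapters 2 and 4]{HKM}.

\begin{theorem}\label{thm:equality}
For the Dirichlet Laplacian on $U$ and $x\in U$, the equality
$e(x,x;\lambda)=C_d\lambda^{d/2}$ holds if and only if the component of $U$ containing
$x$ is the ball $x+B_\lambda$ with a relatively closed set of capacity zero removed.
\end{theorem}

\begin{proof}
We may take $x=0$. Let $U_0$ be the component containing $0$. The Dirichlet Laplacian
is the direct sum of those of the components, and removing a relatively closed set of
capacity zero does not change $H_0^1(B)$. So the condition is sufficient.

Conversely, suppose that $e(0,0;\lambda)=\varphi(0)^2$. Theorem \ref{thm:riesz} with
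$\gamma=1$ and $\Lambda=(1+2/d)\lambda$ gives
\[
 \int_{[0,\lambda]}(\Lambda-E)\,de(0,0;E)\leq(\Lambda-\lambda)\,e(0,0;\lambda).
\]
Hence the restriction of the measure $de(0,0;\cdot)$ to $[0,\lambda]$ is concentrated
at $\lambda$. This restriction is the spectral measure of the vector
$e(\cdot,0;\lambda)$. It follows that $f=e(\cdot,0;\lambda)/\varphi(0)$ satisfies
$Hf=\lambda f$, $\|f\|_2=1$ and $f(0)=\varphi(0)$.

By \eqref{dom} we have $|f|\leq e^{\lambda s}e^{s\Delta}|f|$ for all $s>0$. Thus
$(\Delta+\lambda)|f|\geq0$ on $\R^d$ in the sense of distributions. Let $w(r)$ be the
spherical mean of a mollification of $|f|$. Then
\[
 \big(r^{d-1}\varphi^2(w/\varphi)'\big)'=r^{d-1}\varphi\,(\Delta+\lambda)w\geq0
 \qquad(0<r<R).
\]
So $w/\varphi$ is non-decreasing, and $\int_Bw\varphi\geq w(0)/\varphi(0)$. Since $f$ is
continuous at $0$, removing the mollification gives $\int|f|\varphi\geq1$. Both
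functions have norm one, so $|f|=\varphi$ almost everywhere on $\R^d$.

The function $f$ is real analytic and not identically zero on $U_0$, and it vanishes on
the open set $U_0\setminus\overline B$. This set is therefore empty, and $U_0\subset B$.
On the other hand, the continuous function $\varphi=|f|$ belongs to $H_0^1(U)$, so it
vanishes quasi-everywhere outside $U$. Hence $B\setminus U$ has capacity zero. Such a
set does not disconnect $B$, and so $U_0=B\cap U$.
\end{proof}

Because Lemma \ref{lem:mono} is local, Theorem \ref{thm:point} holds for every boundary
condition at points that are not too close to the boundary. We state this in the
setting of \cite{LS}, where $e(x,x;\lambda)$ is an $N\times N$ matrix.

\begin{theorem}\label{thm:general}
Let $H$ be any non-negative self-adjoint extension of $-\Delta$ defined on
$C_c^\infty(U;\C^N)$. If $x\in U$ and
$\operatorname{dist}(x,\partial U)\geq j_1/\sqrt\lambda$, then the operator norm of
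$e(x,x;\lambda)$ is at most $C_d\lambda^{d/2}$. The number $j_1$ cannot be replaced by
a smaller one.
\end{theorem}

\begin{proof}
Take $x=0$. By monotonicity in $\lambda$ it suffices to treat the case
$\overline B\subset U$. Let $f\in\Ran\Pi(\lambda)$ with $\|f\|_2=1$, and let
$u(t)=e^{t(H-\lambda)}f$. By elliptic regularity $u$ is smooth near $\overline B$, and
there $\partial_tu=-\Delta u-\lambda u$. As $\chi$ vanishes on $\partial B$, the real
and imaginary parts of each component of $u$ satisfy \eqref{sub} with equality. Add
the resulting inequalities of Lemma \ref{lem:mono} and let $T\to\infty$. This gives
$\int g|f|^2\leq1$. Shrinking the support of $g$ we obtain $|f(0)|\leq\varphi(0)$, and
the supremum of $|f(0)|^2$ over all such $f$ is the norm of $e(0,0;\lambda)$.

For the last statement take $N=1$ and the ball of radius $\rho<R$ with the Robin
condition $\partial_ru=(\varphi'(\rho)/\varphi(\rho))\,u$. This operator is non-negative
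and has the eigenfunction $\varphi$. Hence
$e(0,0;\lambda)\geq\varphi(0)^2/\int_{|y|<\rho}\varphi^2>C_d\lambda^{d/2}$.
\end{proof}

\section{Magnetic fields}\label{sec:mag}

A strong magnetic field acts like a Dirichlet wall, as was shown by Hempel and Herbst
(\cite{HH}). We prove the special case we need and deduce that no boundary is required
for our constants to be optimal.

\begin{theorem}\label{thm:mag}
Let $d\geq2$. The constants in Theorems \ref{thm:point} and \ref{thm:riesz}, and in the
$L^2\to L^q$ bound of Theorem \ref{thm:conc}, are best possible in the class of
operators $(-i\nabla-A)^2$ on $\R^d$ with $A$ smooth and bounded.
\end{theorem}

\begin{proof}
Let $a(y)=\exp(-1/(|y|^2-R^2))$ for $|y|>R$ and $a=0$ on $\overline B$. Put
$A=(0,a,0,\dots,0)$, $D=\nabla-inA$ and $H_n=(-i\nabla-nA)^2$ for $n\in\mathbb N$. Then
$[D_1,D_2]=-in\,\partial_1a$, and $\partial_1a\neq0$ almost everywhere outside $B$. For
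real $\zeta\in C_c^\infty(\R^d)$ and $u\in H^1(\R^d)$, integration by parts gives
\begin{equation}\label{comm}
 n\,\Big|\int\zeta\,(\partial_1a)\,|u|^2\Big|
 =\big|\langle D_1(\zeta u),D_2u\rangle-\langle D_2(\zeta u),D_1u\rangle\big|
 \leq C_\zeta\big(\|Du\|_2^2+\|u\|_2^2\big),
\end{equation}
with $C_\zeta$ independent of $n$.

Let $u_n=(H_n+1)^{-1}\varphi$ and
\[
 b_n=\langle\varphi,u_n\rangle=\|Du_n\|_2^2+\|u_n\|_2^2\leq1 .
\]
The diamagnetic inequality $|\nabla|u_n||\leq|Du_n|$ (\cite[Theorem 7.21]{LL}) gives
$\||u_n|\|_{H^1}^2\leq b_n$. Choose a subsequence along which $b_n$ tends to
$b=\limsup b_n$ and $|u_n|$ tends to some $w$, weakly in $H^1$ and strongly in
$L^2_{\rm loc}$. By \eqref{comm} we have $(\partial_1a)w^2=0$. So $w$ vanishes almost
everywhere outside $B$, and $w\in H_0^1(B)$. Consequently
\[
 (1+\lambda)\|w\|_2^2\leq\|w\|_{H^1}^2\leq b\leq\langle\varphi,w\rangle\leq\|w\|_2 ,
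\]
which implies $b\leq1/(1+\lambda)$.

Let $\mu_n$ be the spectral measure of $\varphi$ with respect to $H_n$. It is a
probability measure, and $\int E\,d\mu_n(E)=\lambda$ because $A$ vanishes on $B$.
Therefore
\[
 \frac1{(1+\lambda)^2}\int\frac{(E-\lambda)^2}{1+E}\,d\mu_n(E)
 =b_n-\frac1{1+\lambda},
\]
and the non-negative left hand side must tend to zero. For each $\varepsilon>0$ the
spectral projections of $H_n$ thus satisfy $\Pi_n(\lambda+\varepsilon)\varphi\to\varphi$
in $L^2$. By lower semicontinuity of the $L^q$ norms,
\[
 \liminf_{n\to\infty}\|\Pi_n(\lambda+\varepsilon)\|_{L^2\to L^q}\geq\|\varphi\|_q
 \qquad(2\leq q\leq\infty).
\]
As $\varepsilon$ is arbitrary, this proves the statement for Theorems \ref{thm:point}
and \ref{thm:conc}. For Theorem \ref{thm:riesz} take $\lambda=d\Lambda/(d+2\gamma)$ and
$\varepsilon<\Lambda-\lambda$, and use
$(\Lambda-H_n)_+^\gamma\geq(\Lambda-\lambda-\varepsilon)^\gamma\,\Pi_n(\lambda+\varepsilon)$.
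\end{proof}

Write $C_{d,0}=C_d$ and interpret $(\Lambda-H)_+^0$ as $\Pi(\Lambda)$. For $d\geq2$ and
$0\leq\gamma\leq\gamma_d$ we conclude that the smallest $\kappa$ for which
\[
 \big(\Lambda-(-i\nabla-A)^2\big)_+^\gamma(x,x)\leq\kappa\,(\Lambda+\Delta)_+^\gamma(x,x)
\]
holds almost everywhere for all vector potentials $A\in L^2_{\rm loc}(\R^d;\R^d)$ is
\[
 \kappa=(4\pi)^{d/2}\,\frac{\Gamma(\gamma+\frac d2+1)}{\Gamma(\gamma+1)}\,C_{d,\gamma}.
\]
For $\gamma=1$, the case relevant to the eigenvalue sums studied in \cite{ELV,FH}, this
is $1.283\ldots$ in dimension two and $3(3/5)^{3/2}=1.394\ldots$ in dimension three.

\begin{thebibliography}{99}

\bibitem{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of Mathematical Functions},
National Bureau of Standards, 1964.

\bibitem{AD} D. Aldous and P. Diaconis, Strong uniform times and finite random walks,
\emph{Adv. in Appl. Math.} 8 (1987), 69--97.

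\bibitem{Amato} V. Amato, L. Barbato, E. Cristoforoni, A. L. Masiello, C. Nitsch,
C. Trombetti and F. Villone, A unified quantitative approach to Chiti and
Kohler--Jobin inequalities, arXiv:2610.31063.

\bibitem{Bandle} C. Bandle, On symmetrizations in parabolic equations,
\emph{J. Analyse Math.} 30 (1976), 98--112.

\bibitem{BHV} M. van den Berg, R. Hempel and J. Voigt, $L_1$-estimates for
eigenfunctions of the Dirichlet Laplacian, \emph{J. Spectr. Theory} 5 (2015), 829--857.

\bibitem{Chiti1} G. Chiti, An isoperimetric inequality for the eigenfunctions of linear
second order elliptic operators, \emph{Boll. Un. Mat. Ital. A} 1 (1982), 145--151.

\bibitem{Chiti2} G. Chiti, A reverse H\"older inequality for the eigenfunctions of
linear second order elliptic operators, \emph{Z. Angew. Math. Phys.} 33 (1982),
143--148.

\bibitem{Davies} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge
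University Press, 1989.

\bibitem{DF} P. Diaconis and J. A. Fill, Strong stationary times via a new form of
duality, \emph{Ann. Probab.} 18 (1990), 1483--1522.

\bibitem{ELV} L. Erd\H{o}s, M. Loss and V. Vougalter, Diamagnetic behavior of sums of
Dirichlet eigenvalues, \emph{Ann. Inst. Fourier} 50 (2000), 891--907.

\bibitem{FL} J. A. Fill and V. Lyzinski, Strong stationary duality for diffusion
processes, arXiv:1402.5706.

\bibitem{Frank} R. L. Frank, Remarks on eigenvalue estimates and semigroup domination,
arXiv:0903.0561.

\bibitem{FH} R. L. Frank and A. Hansson, Eigenvalue estimates for the Aharonov--Bohm
operator in a domain, arXiv:0710.1089.

\bibitem{FLM} R. L. Frank, A. Laptev and S. Molchanov, Eigenvalue estimates for magnetic
Schr\"odinger operators in domains, \emph{Proc. Amer. Math. Soc.} 136 (2008),
4245--4255.

\bibitem{GM} M. A. Gunes and A. Mondino, A reverse H\"older inequality for first
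eigenfunctions of the Dirichlet Laplacian on $\mathrm{RCD}(K,N)$ spaces,
arXiv:2110.00292.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential
Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{HH} R. Hempel and I. Herbst, Strong magnetic fields, Dirichlet boundaries, and
spectral gaps, \emph{Comm. Math. Phys.} 169 (1995), 237--259.

\bibitem{LS} L. Li and A. Strohmaier, Heat kernel estimates for general boundary
problems, \emph{J. Spectr. Theory} 6 (2016), 903--919.

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical
Society, 2001.

\bibitem{Miclo} L. Miclo, Strong stationary times for one-dimensional diffusions,
arXiv:1311.6442.

\bibitem{PR} L. E. Payne and M. E. Rayner, An isoperimetric inequality for the first
eigenfunction in the fixed membrane problem, \emph{Z. Angew. Math. Phys.} 23 (1972),
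13--15.

\bibitem{Safarov} Yu. Safarov, Fourier Tauberian theorems and applications,
\emph{J. Funct. Anal.} 185 (2001), 111--128.

\end{thebibliography}

\end{document}
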